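\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\QM}{\mathsf{QM}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\pa}{\partial}
\newcommand{\wti}{\widetilde}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Contents and modularity of the instanton series]{Contents of multipartitions and the modularity of the $\mathcal N=2^*$ instanton series in every rank}
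\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nekrasov's instanton series for the $\mathcal N=2^*$ theory with gauge group $U(r)$ is a sum over $r$-tuples of partitions, weighted by the contents of their cells. The S-duality conjecture for this series goes back to Minahan, Nemeschansky and Warner, and was formulated with general equivariant parameters by Bill\`o, Frau, Fucito, Lerda, Morales, Poghossian and Ricci Pacifici. It says that the expansion of the series in large Coulomb parameters has quasimodular coefficients of prescribed weight, and satisfies a heat equation known as the modular anomaly equation. We prove the conjecture for every $r$. Our tools are rank $r$ versions of the $\cU$ and $\cD$ operators of Carrell and Goulden, which add or remove a cell weighted by a power of its content. They give a differential equation, with a unique solution, for an operator whose trace is the instanton series. We show that each term of this solution is a polynomial in the derivatives of $r$ series of power sums at a single point. Quasimodularity, the weights and the heat equation are all deduced from this form of the solution.
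\end{abstract}

\maketitle

\section{Introduction and the instanton series}\label{s1}

Fix an integer $r\ge 1$. An {\em $r$-partition} is an $r$-tuple $\la=(\la^1,\ldots,\la^r)$ of integer partitions. Its {\em cells} are the cells of the $r$ diagrams, and $|\la|$ is their number. A cell $\Box$ is {\em addable} to $\la$ if adjoining it gives an $r$-partition, denoted by $\la+\Box$, and it is then {\em removable} from $\la+\Box$. Let $t_1,t_2,m,a_1,\ldots,a_r$ be indeterminates, and put
\[ \ep=t_1+t_2,\qquad \hbar=-t_1t_2,\qquad \ka=\frac{m(m+\ep)}{\hbar},\qquad a_{ij}=a_i-a_j. \]
The cell in row $i$ and column $j$ of $\la^k$ has {\em content} $c(\Box)=a_k+(j-1)t_1+(i-1)t_2$. We record the contents of $\la$ in the rational function
\begin{equation}\label{defY}
Y_\la(x)=\prod_{i=1}^r(x-a_i)\prod_{\Box\in\la}\zeta(x-c(\Box))=\frac{\prod_{\Box\text{ addable}}(x-c(\Box))}{\prod_{\Box\text{ removable}}(x-c(\Box)-\ep)},\qquad \zeta(x)=\frac{(x-t_1)(x-t_2)}{x(x-\ep)},
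\end{equation}
where the second form comes from telescoping. For two $r$-partitions $\nu,\la$, let
\begin{equation}\label{defN}
N_m(\nu,\la)=\prod_{\Box\in\la}Y_\nu(c(\Box)-m)\prod_{\Box\in\nu}Y_\emptyset(c(\Box)+m+\ep)=\prod_{\Box\in\la}Y_\emptyset(c(\Box)-m)\prod_{\Box\in\nu}Y_\la(c(\Box)+m+\ep).
\end{equation}
The two forms agree because $\zeta(\ep-x)=\zeta(x)$. Up to sign, $N_m(\la,\la)$ equals $\prod_\omega(m+\omega)$, where $\omega$ runs over the $2r|\la|$ tangent weights at the fixed point $\la$ of the moduli space of framed rank $r$ sheaves on the plane (see~\cite{ny}). In particular it is a polynomial in $m$ with $N_0(\la,\la)\ne0$.

This paper is about the {\em instanton series}
\begin{equation}\label{defZ}
Z=\sum_\la q^{|\la|}\,\frac{N_m(\la,\la)}{N_0(\la,\la)}.
\end{equation}
It is the generating series for the equivariant integrals of the Chern polynomials of these moduli spaces, and is Nekrasov's partition function~\cite{nek} for the $\mathcal N=2^*$ theory with gauge group $U(r)$ and mass $m$.

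We will expand $Z$ for large values of the Coulomb parameters $a=(a_1,\ldots,a_r)$. Let $\bbF$ be the field of formal sums $\sum_{d\ge d_0}f_d$, in which $f_d\in\bbQ(t_1,t_2,m,a)$ is homogeneous of degree $-d$ in $a$. It contains $\bbQ(t_1,t_2,m,a)$, and the {\em degree} of an element of $\bbF$ is the degree in $a$ of its first nonzero term. Let $\sA_d$ be the part of degree $-d$ of the ring $\bbQ[m,\ep,\hbar^{\pm1}][a_{ij}^{\pm1}:i<j]$. The {\em one-loop term} is
\begin{equation}\label{defGa}
\Ga=\sum_{i<j}\gamma\Big(\frac{\pa}{\pa a_i}\Big)\log a_{ij},\qquad \gamma(\xi)=-\frac{\sinh(m\xi/2)\,\sinh((m+\ep)\xi/2)}{\sinh(t_1\xi/2)\,\sinh(t_2\xi/2)}=\ka+O(\xi^2).
\end{equation}
Up to a constant, this is the asymptotic expansion of the logarithm of the usual product of double Gamma functions. The normalized instanton series is
\begin{equation}\label{defcZ}
\cZ=e^{\Ga}\prod_{n\ge1}(1-q^n)^{r(1-\ka)}\,Z=\prod_{i<j}a_{ij}^{\ka}\,\sum_{d\ge0}\cZ_d,
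\end{equation}
where $\cZ_d$ is a power series in $q$ whose coefficients are homogeneous of degree $-d$ in $a$.

The S-duality conjecture for $\cZ$ asserts that $\cZ_d$ is a quasimodular form of weight $d$, and that the dependence of $\cZ$ on the Eisenstein series $E_2$ is governed by a heat equation. In the limit $t_1,t_2\to0$ this structure was found by Minahan, Nemeschansky and Warner~\cite{mnw}. For general $t_1,t_2$ it was proposed for $r=2$ in~\cite{hkk,bfglp}, with a related Fourier transform conjecture in~\cite{gmm}. It was proposed for all $r$ in~\cite{bfflmpr}, and checked there and in~\cite{bfflm} against the first terms of~(\ref{defZ}). For $r=2$ the series is a Virasoro conformal block, and derivations by conformal field theory appear in~\cite{kpt,nem}. We know of no earlier proof for $r\ge3$ and general $t_1,t_2$.

To see where the difficulty lies, expand the factors of~(\ref{defZ}) that couple different $\la^i$. This writes $\cZ_d$ as a polynomial in rank one averages of symmetric functions of contents. When $\ep=0$ these averages are quasimodular, by a theorem of Carlsson~\cite{car}. When $\ep\ne0$ they are not: already the average of $\sum c(\Box)$ involves $\sum_n n^2q^n/(1-q^n)$, and Okounkov~\cite{ok} conjectured that in general they are multiple $q$-zeta values. (For recent work on the rank one series of projective surfaces, see~\cite{accx,moz}.) So the conjecture requires all of the non-modular terms to cancel.

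Our approach adapts an idea of Carrell and Goulden~\cite{cg}. They studied a sum over partitions weighted by contents using operators $\cU_k$ and $\cD_k$, which add or remove a cell with weight $c(\Box)^k$ (see also~\cite{las}, and~\cite{thi} for related operators on Jack functions). The action of these operators on Schur functions gives an equation that characterizes the sum, and their expression in power sums allows the equation to be analyzed. We use the same two steps for an operator $V$ whose trace is $Z$.

Section~\ref{s2} states the main result, which proves the conjecture for all $r$, together with two corollaries. In Section~\ref{s3} we introduce the $\cU$ and $\cD$ operators in rank $r$ and commute them with $V$. In Section~\ref{s4} we construct them in power sums, and obtain a differential equation for $V$. The principal new step is in Section~\ref{s5}, where we prove that each term of the solution is {\em local}. Section~\ref{s6} evaluates the trace, identifies the one-loop term, and completes the proof.

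\section{A heat equation for the instanton series}\label{s2}

With $B_k$ the Bernoulli numbers, define the Eisenstein series
\[ G_k(q)=-\frac{B_k}{2k}+\sum_{n\ge1}\frac{n^{k-1}q^n}{1-q^n},\qquad k=2,4,6,\ldots, \]
and set $G_k=0$ for odd $k$, and $E_2=-24G_2$. The ring $\QM=\bbQ[G_2,G_4,G_6]$ of quasimodular forms is a polynomial ring in these three generators~\cite{kz}. It is graded by {\em weight}, with $G_k\in\QM_k$, and $G_k\in\bbQ[G_4,G_6]$ for $k\ge4$. We write $\nabla^2=\sum_i\pa^2/\pa a_i^2$. The following theorem is our main result. Like the conjecture, it concerns the formal expansion in $a$, and makes no claim that the sum over $d$ converges.

\begin{theorem}\label{main}
For every $r\ge1$ and $d\ge 0$ we have $\cZ_d\in\sA_d\otimes\QM_d$. Moreover,
\begin{equation}\label{heat}
\frac{\pa\cZ}{\pa E_2}=\frac{t_1t_2}{24}\,\nabla^2\cZ .
\end{equation}
\end{theorem}

For example, the theorem gives $\cZ_2=2\hbar\ka(\ka-1)G_2\sum_{i<j}a_{ij}^{-2}$. This agrees with~(\ref{defGa}) and with the coefficient of $q$ in $Z$, which is $(1-\ka)\sum_i\prod_{j\ne i}\big(1-\frac{\hbar\ka}{a_{ij}(a_{ij}+\ep)}\big)$. Taking logarithms gives the conjecture in the form used in~\cite{bfflmpr,bfflm}.

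\begin{corollary}\label{anomaly}
Let $F=-t_1t_2\log\cZ$. For $d\ge1$, the term of degree $-d$ in $F$ is quasimodular of weight $d$, and
\[ \frac{\pa F}{\pa E_2}+\frac1{24}\sum_{i=1}^r\Big(\frac{\pa F}{\pa a_i}\Big)^2-\frac{t_1t_2}{24}\nabla^2F=0. \]
\end{corollary}

By Theorem~\ref{main}, each $\cZ_d$ converges for $|q|<1$, so we may put $q=e^{2\pi\mathrm i\tau}$ and write $\cZ=\cZ(a,\tau)$.

\begin{corollary}\label{sdual}
As formal series in $a$,
\[ \cZ(\tau a,-1/\tau)=\tau^{\ka\binom r2}\exp\Big(\frac{t_1t_2}{4\pi\mathrm i\tau}\nabla^2\Big)\cZ(a,\tau). \]
\end{corollary}

\begin{proof}
For $f\in\QM_d$ we have $f(-1/\tau)=\tau^d\exp\big(\frac{6}{\pi\mathrm i\tau}\frac{\pa}{\pa E_2}\big)f(\tau)$. Apply this to each $\cZ_d$, and use~(\ref{heat}).
\end{proof}

The exponential in Corollary~\ref{sdual} is the stationary phase expansion of a Gaussian integral. Thus, up to a factor independent of $a$, the substitution $\tau\mapsto-1/\tau$ acts on $q^{\sum_i a_i^2/2\hbar}\cZ$ as the formal Fourier transform in $a$.

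\section{The $\cU$ and $\cD$ operators in rank $r$}\label{s3}

Let $\cF$ be the polynomial ring over $\bbQ(t_1,t_2,m,a)$ in $r$ sets of power sums $p_{i,k}$, $1\le i\le r$, $k\ge1$. We grade it by {\em size}, where $p_{i,k}$ has size $k$, and we put $p_{i,-k}=\hbar k\,\pa/\pa p_{i,k}$ for $k\ge 1$. The join-cut operator in rank $r$ is
\begin{align}\label{defDe}
\De={}&\frac1{2\hbar}\sum_i\sum_{k,l\ge1}\big(p_{i,k}\,p_{i,l}\,p_{i,-k-l}+p_{i,k+l}\,p_{i,-k}\,p_{i,-l}\big)\\
&+\frac1\hbar\sum_i\sum_{k\ge1}\Big(a_i+\frac{\ep(k-1)}2\Big)p_{i,k}\,p_{i,-k}+\frac\ep\hbar\sum_{i<j}\sum_{k\ge1}k\,p_{i,k}\,p_{j,-k}.\notag
\end{align}
Following the rank one construction in~\cite{cg}, define
\[ \cU_0=\sum_ip_{i,1},\qquad \cD_0=\sum_ip_{i,-1},\qquad \cU_k=[\De,\cU_{k-1}],\qquad \cD_k=[\cD_{k-1},\De],\quad k\ge1, \]
and let $\cU(x)=\sum_{k\ge0}\cU_kx^{-k-1}$ and $\cD(x)=\sum_{k\ge0}\cD_kx^{-k-1}$. For a cell $\Box$ addable to $\la$, let
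\[ u(\la,\Box)=\Res_{x=c(\Box)}\frac1{Y_\la(x)},\qquad v(\la,\Box)=-\Res_{x=c(\Box)+\ep}Y_{\la+\Box}(x). \]
Both are nonzero by~(\ref{defY}).

We need one result from the literature. It is the identification of $\cF$ with the localized equivariant cohomology of the moduli spaces, due to Schiffmann and Vasserot~\cite{sv} and to Maulik and Okounkov~\cite[Chapters 12 and 14]{mo}. Under this identification $\De$ is multiplication by the first Chern class of the tautological bundle, and the basis below consists of the rescaled fixed point classes. For the coefficients written as residues, see~\cite{bmz}. When $r=1$ the basis consists of Jack functions, and~(\ref{pieri}) is their Pieri rule.

\begin{theorem}[\cite{sv,mo}]\label{basis}
There is a basis $\{J_\la\}$ of $\cF$ indexed by $r$-partitions, with $J_\emptyset=1$ and $J_\la$ of size $|\la|$, such that $\De J_\la=\sum_{\Box\in\la}c(\Box)\,J_\la$ and
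\begin{equation}\label{pieri}
\cU_0J_\la=\sum_{\nu=\la+\Box}u(\la,\Box)J_\nu,\qquad \cD_0J_\nu=\sum_{\nu=\la+\Box}v(\la,\Box)J_\la .
\end{equation}
\end{theorem}

It follows that $\cU_k$ and $\cD_k$ act as in~(\ref{pieri}) with an extra factor $c(\Box)^k$, and that $\cU(x)$ and $\cD(x)$ act with an extra factor $1/(x-c(\Box))$.

Now define a linear map from $\cF$ to its completion by
\[ VJ_\la=\sum_\nu V_{\nu\la}J_\nu,\qquad V_{\nu\la}=\frac{N_m(\nu,\la)}{N_0(\nu,\nu)}. \]
This is the rank $r$ Ext operator, which for $r=1$ was determined by Carlsson and Okounkov~\cite{co}. By~(\ref{defZ}), $Z$ is the trace of $V$ graded by $q^{\rm size}$. The next result commutes $V$ with the $\cU$ and $\cD$ operators. Identities of this kind were found in~\cite{kmz,bmz}.

\begin{proposition}\label{UDV}
Let $Y(x)$ be the operator defined by $Y(x)J_\la=Y_\la(x)J_\la$. Then
\begin{align}
V+V\cU(x)-\cU(x-m-\ep)V&=Y(x-m)\,V\,Y(x)^{-1},\label{UV}\\
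V+\cD(x-m)V-V\cD(x)&=Y(x-m)^{-1}\,V\,Y(x+\ep).\label{DV}
\end{align}
In particular, $[\cU_0,V]=rmV$ and $[\cD_0,V]=r(m+\ep)V$.
\end{proposition}

\begin{proof}
Write $c=c(\Box)$. By~(\ref{defN}), we have $N_m(\nu+\Box,\nu+\Box)/N_m(\nu,\nu)=Y_\nu(c-m)Y_{\nu+\Box}(c+m+\ep)$, and at $m=0$ this becomes $v(\nu,\Box)/u(\nu,\Box)$. Using~(\ref{defN}) again, we obtain
\begin{equation}\label{Vrec}
V_{\nu,\la+\Box}=Y_\nu(c-m)V_{\nu\la},\qquad v(\nu,\Box)V_{\nu+\Box,\la}=u(\nu,\Box)Y_\la(c+m+\ep)V_{\nu\la}.
\end{equation}
The $(\nu,\la)$ entry of each side of~(\ref{UV}) is a rational function of $x$ with value $V_{\nu\la}$ at infinity. Its poles are simple, and lie at $x=c$ for $\Box$ addable to $\la$, and at $x=c+m+\ep$ for $\Box$ removable from $\nu$. The residues of the two sides agree, by the first and second identities in~(\ref{Vrec}) respectively. In~(\ref{DV}) the poles lie at $x=c$ for $\Box$ removable from $\la$, and at $x=c+m$ for $\Box$ addable to $\nu$, and the same two identities apply. The last statement is the coefficient of $x^{-1}$.
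\end{proof}

\section{A differential equation for the operator $V$}\label{s4}

Let $z$ be a new indeterminate, let $D=z\frac d{dz}$, and put
\[ P_i=\sum_{k\ge1}p_{i,k}z^{-k},\qquad P_i^\perp=\sum_{k\ge1}p_{i,-k}z^k,\qquad \Phi_i=a_i+P_i+P_i^\perp, \]
with $P=\sum_iP_i$ and $P^\perp=\sum_iP_i^\perp$. From now on $x$ and $z$ do not commute, but satisfy $zx=(x+\ep)z$. Equivalently, $[x,f]=-\ep\,Df$ for a series $f$ in $z$. The {\em Miura operator} is
\[ \cL=(x-\Phi_r)\cdots(x-\Phi_2)(x-\Phi_1). \]
Its coefficient of $z^k$ is a polynomial in $x$ whose coefficients are operators on $\cF$ that lower size by $k$.

\begin{lemma}\label{lax}
The operator $\cL$ commutes with $\cU_0-\frac\hbar\ep z$ and with $\cD_0-\frac\hbar\ep z^{-1}$. With $K=x(x-\ep)/2\ep$, it also satisfies
\[ (\De-K+DP)\,\cL=\cL\,(\De-K-DP^\perp). \]
\end{lemma}

\begin{proof}
The first statement holds for each factor $x-\Phi_i$, since $[\cU_0,\Phi_i]=-\hbar z$, $[\cD_0,\Phi_i]=\hbar z^{-1}$ and $[z^{\pm1},x]=\pm\ep z^{\pm1}$. For the second, we have
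\begin{align*}
[\De,\Phi_i]&=-(DP_i)\Phi_i-\Phi_i(DP_i^\perp)+\tfrac\ep2\big(D\Phi_i+D^2P_i-D^2P_i^\perp\big)+\ep\sum_{j<i}D^2P_j-\ep\sum_{j>i}D^2P_j^\perp,\\
[K,\Phi_i]&=-(D\Phi_i)x+\tfrac\ep2\big(D\Phi_i+D^2\Phi_i\big),
\end{align*}
the first directly from~(\ref{defDe}). Subtracting, we find that
\[ [\De-K,\,x-\Phi_i]=-A_i(x-\Phi_i)+(x-\Phi_i)A_{i-1},\qquad A_i=\sum_{j\le i}DP_j-\sum_{j>i}DP_j^\perp . \]
By the product rule the commutator with $\cL$ telescopes, to give $[\De-K,\cL]=-A_r\cL+\cL A_0$.
\end{proof}

There is a unique factorization $\cL=L_-L_0L_+$ into Laurent series in $x^{-1}$, in which $L_0=x^r+\cdots$ is free of $z$, and $L_--1$ and $L_+-1$ are $O(x^{-1})$ and contain only negative and only positive powers of $z$, respectively. Indeed, at each order in $x^{-1}$ the three new coefficients are found by splitting a known series into its negative, constant and positive parts in $z$. In each factor the coefficient of $z^k$ lowers size by $k$, and so every matrix entry of the products below is a finite sum at each order in $x$ and $z$.

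This factorization constructs the operators of Section~\ref{s3} in terms of power sums. For $r=1$ it is equivalent to the Lax operator construction of Nazarov and Sklyanin~\cite{ns}, and its $q$-analogue for all $r$ is due to Negu\c t~\cite{neg1}.

\begin{proposition}\label{gauss}
We have $L_0=Y(x)$, $\;L_-=1-z^{-1}\cU(x)+O(z^{-2})$ and $L_+=1-\cD(x)z+O(z^2)$. Also
\begin{equation}\label{conj}
L_-^{-1}\big(\cU_0-\tfrac\hbar\ep z\big)L_-=L_0\,\cU_0L_0^{-1}-\tfrac\hbar\ep z,\qquad
L_+\big(\cD_0-\tfrac\hbar\ep z^{-1}\big)L_+^{-1}=L_0^{-1}\cD_0L_0-\tfrac\hbar\ep z^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Each identity in Lemma~\ref{lax} has the form $A\cL=\cL B$, which we rewrite as
\begin{equation}\label{AB}
(L_-^{-1}AL_-)L_0=L_0(L_+BL_+^{-1}).
\end{equation}
For $A=B=\cU_0-\frac\hbar\ep z$, the highest term in $z$ on the left is $-\frac\hbar\ep zL_0$, and the lowest term on the right is $L_0\,\cU_0$. Hence each side is the sum of these two terms, which is the first identity in~(\ref{conj}). The second is obtained in the same way.

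For the identity involving $\De$, the left side of~(\ref{AB}) has no positive powers of $z$ and the right side has no negative powers. So both reduce to their constant terms, which gives $[\De,L_0]=0$ and
\[ (\De-K+DP)L_-=L_-(\De-K),\qquad L_+(\De-K-DP^\perp)=(\De-K)L_+ . \]
Write $L_-=1+\alpha z^{-1}+\cdots$ and $L_+=1+\beta z+\cdots$. The coefficients of $z^{-1}$ and $z$ in these two equations are $[\De,\alpha]-(x-\ep)\alpha=\cU_0$ and $[\beta,\De]-x\beta=\cD_0$. Therefore $\alpha=-\cU(x-\ep)$ and $\beta=-\cD(x)$, as claimed.

Now the constant term in $z$ of the first identity in~(\ref{conj}) is $L_0\,\cU_0L_0^{-1}=\cU_0+\frac\hbar\ep(\cU(x)-\cU(x-\ep))$. Take the commutator with $\De$ a total of $k$ times, and note that $1+\frac\hbar\ep\big(\frac1x-\frac1{x-\ep}\big)=\zeta(x)$. If $L_0J_\la=Y_\la(x)J_\la$, this gives
\[ \sum_{\Box\text{ addable}}c(\Box)^k\,u(\la,\Box)\,\big(L_0-Y_{\la+\Box}(x)\big)J_{\la+\Box}=0,\qquad k\ge0. \]
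The addable cells have distinct contents, so every summand is $0$. Finally, $L_0J_\emptyset$ is the constant term in $z$ of $\cL J_\emptyset$, which is $\prod_i(x-a_i)J_\emptyset$. Thus $L_0=Y(x)$, by induction on $|\la|$.
\end{proof}

We can now convert Proposition~\ref{UDV} into an equation that involves only power sums. It is the additive form of a relation of Negu\c t~\cite{neg1,neg2}. A tilde denotes the substitution of $x-m$ for $x$.

\begin{theorem}\label{Veq}
We have $\;\wti\cL\,(1-z)\,V=V\,(1-z)\,\cL$.
\end{theorem}

\begin{proof}
Write $Y=Y(x)$. We will prove that
\begin{equation}\label{halves}
\wti L_-^{-1}V(1-z)L_-=\wti YVY^{-1}-zV,\qquad \wti L_+(1-z)VL_+^{-1}=V-\wti Y^{-1}zVY .
\end{equation}
This suffices, since then both sides in the theorem equal $\wti L_-(\wti YV-zVY)L_+$.

Let $\sigma=\sum_{n\le1}\sigma_n(x)z^n$ be the left side of the first identity. Then $\sigma_1=-V$, and $\sigma_0=\wti YVY^{-1}$ by Proposition~\ref{gauss} and~(\ref{UV}), while $\sigma_n=O(x^{-1})$ for $n<0$. Put $T(x)=Y\cU_0Y^{-1}$. From~(\ref{conj}) and $[\cU_0,V]=rmV$ we get $(\wti T-\frac\hbar\ep z)\sigma=\sigma(T+rm-\frac\hbar\ep z)$, whose coefficient of $z^n$ is
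\[ \tfrac\hbar\ep\big(\sigma_{n-1}(x+\ep)-\sigma_{n-1}(x)\big)=\wti T(x)\sigma_n(x)-\sigma_n(x)\big(T(x+n\ep)+rm\big). \]
For $n=0$ the right side is $\wti Y([\cU_0,V]-rmV)Y^{-1}=0$. A series that is $O(x^{-1})$ and invariant under $x\mapsto x+\ep$ must be $0$. Hence $\sigma_{-1}=0$, and then $\sigma_n=0$ for all $n<0$ by induction.

Similarly, let $\sum_{n\ge0}\pi_n(x)z^n$ be the left side of the second identity. Then $\pi_0=V$, and $\pi_1=-\wti Y^{-1}VY(x+\ep)$ by~(\ref{DV}), while $\pi_n=O(x^{-1})$ for $n>1$. With $S(x)=Y^{-1}\cD_0Y$, the second part of~(\ref{conj}) gives
\[ \tfrac\hbar\ep\big(\pi_{n+1}(x-\ep)-\pi_{n+1}(x)\big)=\wti S(x)\pi_n(x)-\pi_n(x)\big(S(x+n\ep)+r(m+\ep)\big). \]
The right side vanishes for $n=1$, because $[\cD_0,V]=r(m+\ep)V$. So $\pi_n=0$ for all $n>1$.
\end{proof}

\section{Locality of the solution}\label{s5}

\subsection{The equation for the symbol}

A linear map from $\cF$ to its completion can be written in exactly one way as a formal sum of monomials in the $p_{i,k}$, $k\ne0$, with all negative $k$ on the right. Its {\em symbol} is this sum, read as a power series in commuting variables $p_{i,k}$. In a symbol we give $p_{i,k}$ size $|k|$, and we write $\pa_{i,k}=\pa/\pa p_{i,k}$ for all $k\neq0$. Write the symbol of $V$ as $EW$, where
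\[ E=\exp\Big(\sum_i\sum_{k\ge1}\frac{(m+\ep)p_{i,k}-m\,p_{i,-k}}{\hbar k}\Big). \]
Then $W$ is a power series with coefficients in $\bbF$ and constant term $V_{\emptyset\emptyset}=1$.

For $k\ge1$, left multiplication by $p_{i,-k}$ acts on symbols as $p_{i,-k}+\hbar k\pa_{i,k}$, and right multiplication by $p_{i,k}$ acts as $p_{i,k}+\hbar k\pa_{i,-k}$. The other two products simply multiply the symbol by the variable. Since $\big(x-\frac{\ep z}{1-z}\big)(1-z)=(1-z)x$, Theorem~\ref{Veq} therefore says that $X=W$ satisfies
\begin{equation}\label{pde}
(1-z)(\cL^+-\cL^-)X=0,
\end{equation}
where $\cL^\pm=(x-\Phi_r-\Psi_r^\pm)\cdots(x-\Phi_1-\Psi_1^\pm)$, each $\Phi_i$ acts by multiplication, and
\[ \Psi_i^+=m\sum_{k\ge0}z^k+\hbar\sum_{k\ge1}kz^k\pa_{i,k},\qquad \Psi_i^-=-m\sum_{k\ge1}z^{-k}+\hbar\sum_{k\ge1}kz^{-k}\pa_{i,-k}. \]

Move all powers of $x$ to the right, and write $\cL^+-\cL^-=\sum_kz^kC_k(x)$. Then~(\ref{pde}) says that $C_kX=C_0X$ for all $k\ne0$. Each $C_k$ is a polynomial of degree at most $r-1$ in $x-a_1,\ldots,x-a_r$, and its part of degree $r-1$ is $-\sum_i(m+\hbar k\pa_{i,k})\prod_{j\ne i}(x-a_j)$. Evaluating at $x=a_1,\ldots,a_r$, we see that~(\ref{pde}) is equivalent to the system
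\begin{equation}\label{system}
\hbar k\prod_{j\ne i}a_{ij}\cdot\pa_{i,k}X=C_{i,k}X,\qquad 1\le i\le r,\quad k\ne0,
\end{equation}
where $C_{i,k}$ consists of the terms of $C_k(a_i)-C_0(a_i)$ of degree at most $r-2$ in the $a_{ij}$.

\begin{lemma}\label{unique}
The solutions of~(\ref{pde}) with coefficients in $\bbF$ are the $\bbF$-multiples of $W$. Moreover $W=\sum_{d\ge0}W_d$, where $W_0=1$ and $W_d$ has coefficients in $\sA_d$.
\end{lemma}

\begin{proof}
In each factor of $\cL^+$, a term containing $z^k$ changes size by at least $-k$, and in each factor of $\cL^-$ it changes size by at least $k$. So $C_{i,k}$ lowers size by at most $|k|$.

Let $X$ be a solution, and consider its finitely many coefficients of size at most $n$. Suppose that they are not all $0$, and let $\delta$ be their largest degree. If a monomial $M$ of size at most $n$ is divisible by $p_{i,k}$, then the coefficient of $M/p_{i,k}$ in~(\ref{system}) shows that the coefficient of $M$ in $X$ has degree at most $\delta-1$. Hence only the constant term can have degree $\delta$. It follows that a solution with constant term $0$ is $0$, and that all nonconstant coefficients of $W$ have negative degree. Separating~(\ref{system}) by degree now shows inductively that the coefficients of $W_d$ lie in $\sA_d$.
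\end{proof}

\subsection{Local series}

In~\cite{cg}, the $\cU$ operators are expressed through the series $P+P^\perp$ and its derivatives under $D$. Here we need the values of such series at $z=1$,
\[ Q_{i,n}=D^n(P_i+P_i^\perp)\big|_{z=1}=\sum_{k\ne0}(-k)^np_{i,k},\qquad n\ge0. \]
These are linearly independent linear forms, so they are algebraically independent. We say that a symbol is {\em local} if it is a polynomial in finitely many $Q_{i,n}$. A {\em local series} is a sum $\sum_{d\ge d_0}X_d$ in which each $X_d$ is local, with coefficients homogeneous of degree $-d$ in $a$. On local series we have
\begin{equation}\label{chain}
\pa_{i,k}=\sum_{n\ge0}(-k)^n\frac{\pa}{\pa Q_{i,n}},\qquad k\ne0.
\end{equation}

Put $z=e^y$, so that $[x,f]=-\ep\,df/dy$. For a Laurent series $g(y)$, define $\cL[g]=(x-\Theta_r)\cdots(x-\Theta_1)$, where
\begin{equation}\label{defTh}
\Theta_i=a_i+\sum_{n\ge0}Q_{i,n}\frac{y^n}{n!}+m\,g(y)+\hbar\sum_{n\ge0}(-1)^ng^{(n+1)}(y)\frac{\pa}{\pa Q_{i,n}} .
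\end{equation}
Again we write $\cL[g]$ with the powers of $x$ on the right. We call a local series $X$ a {\em $g$-solution} if the Laurent series $\cL[g]X$ has at most a simple pole at $y=0$.

\begin{theorem}\label{local}
The series $W$ is local. For $g=1/(1-e^y)$, the $g$-solutions are exactly the $\bbF$-multiples of $W$.
\end{theorem}

\begin{proof}
Let $X$ be local. By~(\ref{chain}), the operators $\Psi_i^+$ and $\Psi_i^-$ act on local symbols as the expansions at $z=0$ and $z=\infty$ of the single operator
\[ \frac m{1-z}+\hbar\sum_{n\ge0}(-1)^n\Big(D^{n+1}\frac1{1-z}\Big)\frac{\pa}{\pa Q_{i,n}}. \]
The derivatives in $\Psi^\pm_i$ do not act on $\Phi_j$ for $j\ne i$. So $\cL^+X$ and $\cL^-X$ are the two expansions of one finite sum, each of whose terms is the product of a polynomial in $1/(1-z)$, a monomial in the $D^n\Phi_i$, a local symbol and a power of $x$. In this sum, the coefficient $f(z)$ of any monomial in $x$ and the $p_{i,k}$ is rational, with poles only at $0,1,\infty$. By the residue theorem, the coefficient of $z^k$ in the difference of the two expansions of $f$ is $-\Res_{z=1}f(z)z^{-k-1}dz$. Since $\Phi_i$ has Taylor series $a_i+\sum_nQ_{i,n}y^n/n!$, we conclude that
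\begin{equation}\label{residue}
C_kX=-\Res_{y=0}e^{-ky}\,\cL[g]X\,dy\qquad\text{for all integers $k$.}
\end{equation}
This identity holds separately for each homogeneous part of the operators in $(x,a)$. In particular $C_{i,k}X$ is a polynomial in $k$, with local coefficients, that vanishes at $k=0$.

Now suppose that $W_0,\ldots,W_{d-1}$ are local. The part of~(\ref{system}) of degree $r-1-d$ has only these on its right side. Dividing by $k$, we obtain $\pa_{i,k}W_d=\sum_n(-k)^nH_{i,n}$ for all $k\ne0$, where the sum is finite and the $H_{i,n}$ are local. Then
\[ \sum_i\sum_{k\ne0}p_{i,k}\,\pa_{i,k}W_d=\sum_{i,n}Q_{i,n}H_{i,n} \]
is local. The operator on the left multiplies each monomial by its number of factors, and the $Q_{i,n}$ are linear, so $W_d$ is local. This proves the first statement by induction.

By~(\ref{residue}), a local series $X$ is a $g$-solution exactly when $C_kX$ is independent of $k$. This is~(\ref{pde}), so the second statement follows from Lemma~\ref{unique}.
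\end{proof}

Next we remove the regular part of $g$. This is where the constant terms of the Eisenstein series enter, because
\begin{equation}\label{bern}
\frac1{1-e^y}=-\frac1y+\frac12+2\sum_{k\ge2}G_k(0)\frac{y^{k-1}}{(k-1)!}.
\end{equation}
Define the second order operator
\[ \cG(q)=\hbar\sum_i\sum_{n,l\ge0}(-1)^nG_{n+l+2}(q)\frac{\pa^2}{\pa Q_{i,n}\,\pa Q_{i,l}}, \]
and let $W^\circ=e^{-\cG(0)}W$, which is a local series with leading term $1$. We also use the Euler operators
\[ \cE_a=\sum_ia_i\frac\pa{\pa a_i},\qquad \cE=\cE_a+\sum_{i,n}(n+1)Q_{i,n}\frac\pa{\pa Q_{i,n}} . \]

\begin{corollary}\label{symm}
We have $\sum_i\pa W/\pa Q_{i,n}=0$ for all $n\ge0$. There are $\rho,\theta_1,\ldots,\theta_r\in\bbF$, containing only terms of negative degree, such that
\begin{equation}\label{eigen}
\cE W^\circ=\rho\,W^\circ,\qquad \frac{\pa W^\circ}{\pa Q_{i,0}}=\Big(\frac\pa{\pa a_i}+\theta_i\Big)W^\circ,\qquad \frac{\pa\rho}{\pa a_i}=-(\cE_a+1)\theta_i .
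\end{equation}
The second equation also holds for $W$, and the term of degree $-1$ in $\theta_i$ is $\ka\sum_{j\ne i}a_{ij}^{-1}$.
\end{corollary}

\begin{proof}
Whenever $g+1/y$ is regular at $y=0$, the coefficient of $y^{-n-2}x^{r-1}$ in $\cL[g]$ is $-\hbar\,(n+1)!\sum_i\pa/\pa Q_{i,n}$. This gives the first statement, and shows that every $g$-solution is unchanged by translations of the $Q_{i,n}$ that do not depend on $i$. The same is true if the term $m\,g(y)$ in~(\ref{defTh}) is replaced by $-m/y$. This replacement is conjugation by such a translation, so it does not affect the set of solutions.

Once the replacement is made, (\ref{bern}) shows that $\Theta_i$ for $g=1/(1-e^y)$ is obtained from $\Theta_i$ for $g=-1/y$ by the conjugation $\Theta_i\mapsto e^{\cG(0)}\Theta_ie^{-\cG(0)}$. So, by Theorem~\ref{local}, the $(-1/y)$-solutions are the $\bbF$-multiples of $W^\circ$. For $g=-1/y$ we have $\Theta_i=a_i+\psi_i$, where
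\[ \psi_i=\sum_{n\ge0}Q_{i,n}\frac{y^n}{n!}-\frac my+\hbar\sum_{n\ge0}\frac{(n+1)!}{y^{n+2}}\frac\pa{\pa Q_{i,n}}. \]
Thus $\cL[-1/y]$ is homogeneous when $x,a_i,Q_{i,n},y$ are given degrees $1,1,n+1,-1$, and it depends on $a_i$ and $Q_{i,0}$ only through their sum. It follows that $\cE$ and $\delta_i=\pa/\pa Q_{i,0}-\pa/\pa a_i$ map solutions to solutions. This proves the first two equations in~(\ref{eigen}), and the degrees are negative because $W^\circ$ has leading term $1$. The third equation is the identity $[\cE,\delta_i]=-\delta_i$ applied to $W^\circ$. Since $\delta_i$ commutes with $\cG(0)$, we also have $\delta_iW=\theta_iW$.

Finally, the parts of $\cL[-1/y]$ of degrees $r-1$ and $r-2$ in $(x,a)$ are
\[ -\sum_i\psi_i\prod_{j\ne i}(x-a_j),\qquad \sum_{i<j}\Big(\psi_j\psi_i+\ep\frac{d\psi_i}{dy}\Big)\prod_{l\ne i,j}(x-a_l). \]
Let $W_1^\circ$ be the term of degree $-1$ in $W^\circ$. In $\cL[-1/y]W^\circ$, take the coefficient of $y^{-2}$ in degree $r-2$, and put $x=a_i$. This gives $\hbar\,\pa W^\circ_1/\pa Q_{i,0}=m(m+\ep)\sum_{j\ne i}a_{ij}^{-1}$, which is the last statement.
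\end{proof}

\section{Application to the instanton series}\label{s6}

\subsection{The trace}

Traces of local operators on a Fock space are known to be quasimodular (see~\cite{dmn}). The next result carries out the computation for $V$.

\begin{proposition}\label{trace}
Let $Z^\circ=\prod_{n\ge1}(1-q^n)^{r(1-\ka)}Z$. Then
\begin{equation}\label{traceformula}
Z^\circ=e^{\cG(q)}W^\circ\Big|_{Q=0},
\end{equation}
so the term of degree $-d$ in $Z^\circ$ lies in $\sA_d\otimes\QM$. If $\wt$ is the operator that multiplies $\QM_k$ by $k$, then
\begin{equation}\label{Zeqs}
(\cE_a+\wt)Z^\circ=\rho\,Z^\circ,\qquad \frac{\pa Z^\circ}{\pa G_2}=\hbar\sum_i\Big(\frac\pa{\pa a_i}+\theta_i\Big)^2Z^\circ .
\end{equation}
\end{proposition}

\begin{proof}
On polynomials in the single variable $p_{i,k}$, the graded trace of $p_{i,k}^j\,p_{i,-k}^l$ is $0$ for $j\ne l$, and is $j!\,(\hbar kq^k)^j/(1-q^k)^{j+1}$ for $j=l$. Therefore
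\[ Z=\prod_{n\ge1}(1-q^n)^{-r}\cdot\exp\Big(\hbar\sum_i\sum_{k\ge1}\frac{kq^k}{1-q^k}\,\pa_{i,k}\pa_{i,-k}\Big)EW\Big|_{p=0}. \]
Moving $E$ to the left replaces $\pa_{i,k}$ by $\pa_{i,k}+\frac{m+\ep}{\hbar k}$, and $\pa_{i,-k}$ by $\pa_{i,-k}-\frac m{\hbar k}$. The resulting constant in the exponent contributes $\prod_n(1-q^n)^{r\ka}$. The first order terms are multiples of $\sum_i\pa_{i,\pm k}$, which annihilate $W$ by Corollary~\ref{symm}. By~(\ref{chain}), the second order terms act as
\[ \hbar\sum_i\sum_{n,l\ge0}(-1)^n\sum_{k\ge1}\frac{k^{n+l+1}q^k}{1-q^k}\,\frac{\pa^2}{\pa Q_{i,n}\,\pa Q_{i,l}}. \]
Here the terms with $n+l$ odd cancel in pairs on interchanging $n$ and $l$, leaving $\cG(q)-\cG(0)$. This proves~(\ref{traceformula}).

The map $X\mapsto e^{\cG(q)}X|_{Q=0}$ sends $Q_{i_1,n_1}\cdots Q_{i_s,n_s}$ to a quasimodular form of weight $\sum_j(n_j+1)$. So the first equation in~(\ref{eigen}) gives the first in~(\ref{Zeqs}). Also $\pa\cG(q)/\pa G_2=\hbar\sum_i\pa^2/\pa Q_{i,0}^2$, so the second equation in~(\ref{eigen}) gives the second in~(\ref{Zeqs}).
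\end{proof}

\subsection{One-row partitions and the one-loop term}

It remains to identify the $\theta_i$. We begin with $\theta_1$, which can be read from the entries of $V$ indexed by a single row.

\begin{proposition}\label{onerow}
We have $\theta_1=\pa\Ga/\pa a_1$.
\end{proposition}

\begin{proof}
Write $\pa=\pa/\pa a_1$, and let $(k)$ denote the $r$-partition in which $\la^1$ is a row of length $k$ and the other components are empty. Let
\[ h(s)=\sum_{k\ge0}h_ks^k=\exp\Big(\sum_{k\ge1}\frac{p_{1,k}s^k}{kt_1}\Big), \]
so that $p_{1,-k}h=-t_2s^kh$, and $p_{j,-k}h=0$ for $j>1$. Substituting in~(\ref{defDe}) gives $\De h=a_1sh'+\frac12t_1s^2h''$. Thus $h_k$ is an eigenvector of $\De$ with eigenvalue $ka_1+\binom k2t_1$. No $r$-partition other than $(k)$ has this sum of contents, so $J_{(k)}=n_kh_k$ for some scalar $n_k$. We have $\cD_0h_{k+1}=-t_2h_k$, while~(\ref{pieri}) and~(\ref{defY}) give
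\[ \cD_0J_{(k+1)}=-(k+1)t_1t_2\prod_{j>1}(a_{1j}+kt_1+\ep)\,J_{(k)} . \]
Hence $n_k=k!\,t_1^k\prod_{l=0}^{k-1}\prod_{j>1}(a_{1j}+lt_1+\ep)$. Also $V_{\emptyset,(k)}=\prod_{l=0}^{k-1}Y_\emptyset(a_1+lt_1-m)$. So, with $b=m/t_1$, the constant term of $Vh(s)$ is
\[ \sum_{k\ge0}\binom bk(-s)^kR(k),\qquad R(k)=\prod_{j>1}\prod_{l=0}^{k-1}\frac{a_{1j}+lt_1-m}{a_{1j}+lt_1+\ep}=\exp\Big(\frac{e^{kt_1\pa}-1}{e^{t_1\pa}-1}\big(e^{-m\pa}-e^{\ep\pa}\big)\sum_{j>1}\log a_{1j}\Big). \]
The last expression shows that each homogeneous term of $R(k)$ is a polynomial in $k$.

On the other hand, this constant term is the symbol $EW$ evaluated at $p_{1,-k}=-t_2s^k$, $k\ge1$, with all other variables equal to $0$. There $E=(1-s)^b$, and $Q_{1,n}=-t_2\sum_{k\ge1}k^ns^k$. For this value of $W$ we therefore have
\[ W=(1-s)^{-b}\sum_{k\ge0}\binom bk(-s)^kR(k). \]
In each degree, both sides are polynomials in $1/(1-s)$, and we evaluate them at $s=\infty$. On the left, $Q_{1,0}$ becomes $t_2$, and $Q_{1,n}$ becomes $0$ for $n\ge1$. On the right, a term $k(k-1)\cdots(k-j+1)$ of $R(k)$ contributes $b(b-1)\cdots(b-j+1)\big(\frac s{s-1}\big)^j$, so the value is $R(b)$.

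Let $\phi(\xi)$ be the value of $W$ when $Q_{1,0}=\xi$ and all other $Q_{i,n}$ are $0$. We have shown that
\[ \log\phi(t_2)=\log R(b)=\frac{(e^{m\pa}-1)(e^{-m\pa}-e^{\ep\pa})}{e^{t_1\pa}-1}\sum_{j>1}\log a_{1j}=(e^{t_2\pa}-1)\,\Ga, \]
where the last equality is~(\ref{defGa}). But $\phi(0)=1$, and $(\pa/\pa\xi-\pa)\log\phi=\theta_1$ by Corollary~\ref{symm}. Therefore $\log\phi(t_2)=\frac{e^{t_2\pa}-1}{\pa}\,\theta_1$. The operator $\frac{e^{t_2\pa}-1}\pa$ is invertible on $\bbF$, and the result follows.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By~(\ref{eigen}), for every $i$ we have
\begin{equation}\label{last}
\frac\pa{\pa a_i}\big(\rho+\cE_a\Ga\big)=(\cE_a+1)\Big(\frac{\pa\Ga}{\pa a_i}-\theta_i\Big),
\end{equation}
and this is $0$ for $i=1$, by Proposition~\ref{onerow}. Now $Z$ is symmetric in $a_1,\ldots,a_r$, so $\rho$ is symmetric by~(\ref{Zeqs}). Also $\cE_a\Ga$ is symmetric, because $\gamma$ is even. Thus $\rho+\cE_a\Ga$ is independent of every $a_i$, and so it equals its term of degree $0$:
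\begin{equation}\label{rho}
\rho+\cE_a\Ga=\ka\tbinom r2 .
\end{equation}
Then~(\ref{last}) says that $\pa\Ga/\pa a_i-\theta_i$ is homogeneous of degree $-1$. Its term of that degree is $0$, by~(\ref{defGa}) and Corollary~\ref{symm}. Hence $\theta_i=\pa\Ga/\pa a_i$ for all $i$.

Since $\cZ=e^\Ga Z^\circ$, Proposition~\ref{trace} shows that $\cZ_d\in\sA_d\otimes\QM$. With these values of $\rho$ and $\theta_i$, the two equations in~(\ref{Zeqs}) become
\[ (\cE_a+\wt)\cZ=\ka\tbinom r2\cZ,\qquad \frac{\pa\cZ}{\pa G_2}=\hbar\,\nabla^2\cZ . \]
By~(\ref{defcZ}), the first says that $\wt\,\cZ_d=d\,\cZ_d$, so $\cZ_d\in\sA_d\otimes\QM_d$. The second is~(\ref{heat}), since $E_2=-24G_2$ and $\hbar=-t_1t_2$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{accx} V. Alekseev, A. Chakravarty, D. Choi and S. Xu, {\em Qin's quasimodularity conjecture for Hilbert schemes of points}, arXiv:2609.33884.

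\bibitem{bfflm} M. Bill\`o, M. Frau, F. Fucito, A. Lerda and J. F. Morales, {\em S-duality and the prepotential of $\mathcal N=2^*$ theories (I): the ADE algebras}, J. High Energy Phys. 11 (2015), 024.

\bibitem{bfflmpr} M. Bill\`o, M. Frau, F. Fucito, A. Lerda, J. F. Morales, R. Poghossian and D. Ricci Pacifici, {\em Modular anomaly equations in $\mathcal N=2^*$ theories and their large-$N$ limit}, J. High Energy Phys. 10 (2014), 131.

\bibitem{bfglp} M. Bill\`o, M. Frau, L. Gallot, A. Lerda and I. Pesando, {\em Modular anomaly equation, heat kernel and S-duality in $\mathcal N=2$ theories}, J. High Energy Phys. 11 (2013), 123.

\bibitem{bmz} J.-E. Bourgine, Y. Matsuo and H. Zhang, {\em Holomorphic field realization of $\mathrm{SH}^c$ and quantum geometry of quiver gauge theories}, J. High Energy Phys. 04 (2016), 167.

\bibitem{car} E. Carlsson, {\em Vertex operators and quasimodularity of Chern numbers on the Hilbert scheme}, Adv. Math. 229 (2012).

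\bibitem{co} E. Carlsson and A. Okounkov, {\em Exts and vertex operators}, Duke Math. J. 161 (2012).

\bibitem{cg} S. R. Carrell and I. P. Goulden, {\em Contents of partitions and the combinatorics of permutation factorizations in genus $0$}, arXiv:1607.02518.

\bibitem{dmn} C. Dong, G. Mason and K. Nagatomo, {\em Quasi-modular forms and trace functions associated to free boson and lattice vertex operator algebras}, Int. Math. Res. Not. (2001).

\bibitem{gmm} D. Galakhov, A. Mironov and A. Morozov, {\em S-duality as a $\beta$-deformed Fourier transform}, J. High Energy Phys. 08 (2012), 067.

\bibitem{hkk} M.-X. Huang, A.-K. Kashani-Poor and A. Klemm, {\em The $\Omega$ deformed B-model for rigid $\mathcal N=2$ theories}, Ann. Henri Poincar\'e 14 (2013).

\bibitem{kz} M. Kaneko and D. Zagier, {\em A generalized Jacobi theta function and quasimodular forms}, in The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995.

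\bibitem{kmz} S. Kanno, Y. Matsuo and H. Zhang, {\em Extended conformal symmetry and recursion formulae for Nekrasov partition function}, J. High Energy Phys. 08 (2013), 028.

\bibitem{kpt} A.-K. Kashani-Poor and J. Troost, {\em Quantum geometry from the toroidal block}, J. High Energy Phys. 08 (2014), 117.

\bibitem{las} M. Lassalle, {\em Jack polynomials and free cumulants}, arXiv:0802.0448.

\bibitem{mo} D. Maulik and A. Okounkov, {\em Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem{mnw} J. A. Minahan, D. Nemeschansky and N. P. Warner, {\em Instanton expansions for mass deformed $N=4$ super Yang-Mills theories}, Nuclear Phys. B 528 (1998).

\bibitem{moz} S. Mozgovoy, {\em Integrals over Hilbert schemes and multiple $q$-zeta values}, arXiv:2611.16768.

\bibitem{ny} H. Nakajima and K. Yoshioka, {\em Instanton counting on blowup. I. $4$-dimensional pure gauge theory}, Invent. Math. 162 (2005).

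\bibitem{ns} M. Nazarov and E. Sklyanin, {\em Integrable hierarchy of the quantum Benjamin-Ono equation}, SIGMA 9 (2013), 078.

\bibitem{neg1} A. Negu\c t, {\em The $q$-AGT-W relations via shuffle algebras}, Comm. Math. Phys. 358 (2018).

\bibitem{neg2} A. Negu\c t, {\em AGT-W relations for sheaves on surfaces}, Geom. Topol. 27 (2023).

\bibitem{nek} N. Nekrasov, {\em Seiberg-Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. 7 (2003).

\bibitem{nem} N. Nemkov, {\em On modular transformations of non-degenerate toric conformal blocks}, J. High Energy Phys. 10 (2015), 039.

\bibitem{ok} A. Okounkov, {\em Hilbert schemes and multiple $q$-zeta values}, arXiv:1404.3873.

\bibitem{sv} O. Schiffmann and E. Vasserot, {\em Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$}, Publ. Math. Inst. Hautes \'Etudes Sci. 118 (2013).

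\bibitem{thi} J.-Y. Thibon, {\em Jack content operators and the deformed $\mathcal W_{1+\infty}$ algebra}, arXiv:2609.10284.

\end{thebibliography}

\end{document}
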